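\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{Span}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hilbert's tenth problem in uniform\\ higher rank arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic group of rank at least two attached to an anisotropic quadratic form in at least $36$ variables, over a number field with at most one complex place. We prove that, modulo the center, every recursively enumerable subset of $\Gamma^k$ is Diophantine. Consequently, no algorithm decides whether a system of equations over $\Gamma$ has a solution. This gives closed non-positively curved manifolds and biautomatic groups with undecidable Diophantine problem. We know of no earlier example of either kind.

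The proof follows an idea of Avni and Meiri, who trade a uniform statement about an arithmetic group for a rigidity statement about its ultrapower. Here the rigidity statement is a non-standard superrigidity theorem. All results are unconditional.
\end{abstract}

\section{Introduction}

\subsection{Main Result}

Let $\Gamma$ be a finitely generated group. An equation over $\Gamma$ has the form $w=1$, where $w$ is a word in some unknowns and in elements of $\Gamma$. The \emph{Diophantine problem} in $\Gamma$ is to decide whether a given finite system of equations has a solution. A subset of $\Gamma^k$ is \emph{Diophantine} if it is a finite union of projections of solution sets of finite systems. It is \emph{recursively enumerable} if it is the set of values of a recursively enumerable set of $k$-tuples of words in the generators. If the word problem is solvable, then Diophantine sets are recursively enumerable. For the ring $\Z$, the converse is the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat70}, which solved Hilbert's tenth problem.

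The Diophantine problem is known to be decidable in many groups that act geometrically on non-positively curved spaces:
\begin{itemize}
\item In free groups, by Makanin \cite{Mak82}.
\item In hyperbolic groups, by Rips--Sela \cite{RS95} and Dahmani--Guirardel \cite{DG10}. This includes uniform lattices of rank one.
\item In right-angled Artin groups, by Diekert--Muscholl \cite{DM06}.
\item In groups that are virtually direct products of hyperbolic groups, by Ciobanu--Holt--Rees \cite{CHR20}.
\end{itemize}
For linear groups, the known undecidability results come from unipotent elements:
\begin{itemize}
\item Roman'kov \cite{Rom77} proved undecidability in certain free nilpotent groups.
\item Myasnikov--Sohrabi \cite{MS21} and Bunina--Myasnikov--Plotkin \cite{BMP24} proved it in $\mathrm{SL}_n(\Z)$, $n\geq3$, and in other higher rank Chevalley groups, by recovering the ring on a root subgroup.
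\end{itemize}

Uniform higher rank lattices lie between the two lists. They act geometrically on non-positively curved spaces and have no non-trivial unipotents. The closest earlier result is due to Avni and Meiri \cite{AM22}, who showed that many such lattices of orthogonal type are bi-interpretable with $\Z$ and so have undecidable first order theory. That theorem concerns sentences with arbitrary quantifiers and does not settle the question for equations. As far as we know, the Diophantine problem was open for every uniform irreducible higher rank lattice, and no CAT(0) group was known in which it is undecidable.

Denote the Witt index of a quadratic form $f$ over a field $F$ by $i_f(F)$.

\begin{theorem}\label{thm:main}
Let $K$ be a number field with at most one complex place and let $S$ be a finite set of places containing the archimedean ones. Let $(V,f)$ be an anisotropic quadratic space over $K$ of dimension $n\geq36$, let $\Gamma\subseteq\Orth_f(K)$ be an $S$-arithmetic subgroup, and put $Z=\Gamma\cap\{\pm1\}$. Assume that
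\begin{equation}\label{eq:rank}
\sum_{v\in S}i_f(K_v)\geq2 .
\end{equation}
Then every recursively enumerable set $A\subseteq\Gamma^k$ with $Z^kA=A$ is Diophantine.
\end{theorem}

The rank condition is sharp:

\begin{corollary}\label{cor:dichotomy}
Let $K,S,f,\Gamma$ be as in Theorem \ref{thm:main}, but do not assume \eqref{eq:rank}. The Diophantine problem in $\Gamma$ is undecidable if and only if \eqref{eq:rank} holds.
\end{corollary}

By Margulis' arithmeticity theorem and the classification of forms of type $B$, the theorem applies to \emph{every} uniform lattice in $\SO(p,q)$ when $p,q\geq2$ and $p+q\geq37$ is odd. It also applies to lattices of orthogonal type in products of rank one groups $\SO(n-1,1)$. Our method does not reach the remaining uniform lattices, for which we expect the same answer:

\begin{conjecture}
The Diophantine problem is undecidable in every irreducible lattice of a semisimple group of rank at least two.
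\end{conjecture}

\subsection{Applications}

\subsubsection{Non-positive curvature}

\begin{corollary}\label{cor:npc}
\begin{enumerate}
\item There is a closed locally symmetric manifold $M$ of non-positive curvature such that the Diophantine problem in $\pi_1(M)$ is undecidable. No algorithm decides whether a given finite complex containing $M$ retracts onto $M$.
\item There is a torsion-free biautomatic group with undecidable Diophantine problem.
\end{enumerate}
\end{corollary}

\subsubsection{Model theory}

\begin{corollary}\label{cor:model}
Let $\Gamma$ be as in Theorem \ref{thm:main} and assume that $-1\notin\Gamma$. Then every finitely generated subgroup of $\Gamma$ is Diophantine, and $\Gamma$ is bi-interpretable with the ring $\Z$ by positive existential formulas with parameters.
\end{corollary}

For these groups, this strengthens the definability and bi-interpretability theorems of \cite{AM22}.

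\subsection{Sketch of the proof: Superrigidity in non-standard models}

In \cite{AM23}, Avni and Meiri bound the widths of conjugacy classes in anisotropic spin groups. They observe that a width bound in $\Gamma$ is a generation statement in an ultrapower $\Gamma^*$, and they prove that statement by solving a Congruence Subgroup Problem for $\Gamma^*$. We take from them the strategy of proving a classical rigidity theorem for $\Gamma^*$ in order to get a uniform statement about $\Gamma$. We do not use their theorems.

Diophantine definability corresponds to superrigidity. A subset of $\Gamma^k$ is Diophantine as soon as it is preserved by all homomorphisms $\phi:\Gamma^*\to\Gamma^\dagger$ that fix $\Gamma$, where $\Gamma^\dagger$ ranges over the ultrapowers of $\Gamma$. Let $O$ be the ring of $S$-integers. We prove:

\begin{theorem}\label{thm:rigidity}
Let $\Gamma$ be as in Theorem \ref{thm:main} and let $\phi:\Gamma^*\to\Gamma^\dagger$ be a homomorphism which is the identity on $\Gamma$. There is an injective $O$-algebra homomorphism $\theta:O^*\to O^\dagger$ such that $\phi(g)=\pm\theta(g)$ for every $g\in\Gamma^*$.
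\end{theorem}

Ring homomorphisms preserve recursively enumerable sets, so Theorem \ref{thm:main} follows. The proof of Theorem \ref{thm:rigidity} has three steps.

The first step is a width statement. We show that the stabilizer of a vector in $\Gamma^*$ is generated by standard elements and by the pointwise stabilizers of certain $7$-dimensional subspaces. The latter lie in centralizers, which $\phi$ must respect. It follows that $\phi$ acts on a large set of vectors and preserves orthogonality. Factoring an orthogonal group into stabilizers by approximation on quadrics goes back to Kneser \cite{Kne79}, and is used in \cite{ER06,AM22,AM23}.

In the second step we recover addition and multiplication from orthogonality, in the manner of von Staudt. Since $f$ is anisotropic, the coordinates of our vectors are bounded at some real places. So at first $\theta$ is defined only on a subring of $O^*$.

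The third step extends $\theta$ to $O^*$. It uses divisibility in a rank one torus, a device familiar from the work of Denef \cite{Den80} on Hilbert's tenth problem.

\section{Notations}\label{sec:notations}

Until the end of \S\ref{sec:rigidity}, $K,S,V,f,\Gamma$ are as in Theorem \ref{thm:main}.
\begin{itemize}
\item $O$ is the ring of $S$-integers. A \emph{lattice} in a subspace $W\subseteq V$ is a finitely generated $O$-module spanning $W$. Every lattice in $V$ lies in a $\Gamma$-stable one.
\item $\ip{u}{v}$ is the symmetric bilinear form with $\ip vv=f(v)$. We call $f(v)$ the norm of $v$. Since $f$ is anisotropic, all subspaces of $V$ are non-degenerate.
\item For a subspace $X$, $\Gamma_X$ is the pointwise stabilizer of $X$ in $\Gamma$. It is an $S$-arithmetic subgroup of $\Orth(X^\perp)$. For a vector $e$, put $\Gamma_e=\Gamma_{Ke}$.
\item After scaling $f$, at each real place the positive index of $f$ is at least the negative index. Thus the positive index is at least $18$ and the negative index is the Witt index.
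\item A vector is \emph{positive} if its norm is totally positive. A subspace is \emph{positive} if it is positive definite at all real places.
\end{itemize}

We choose places $w_1,w_2\in S$ according to the first of the following cases that applies.
\begin{enumerate}[(I)]
\item $S$ contains a non-real place. Then $w_1=w_2$ is such a place, and it is the complex place if $K$ has one.
\item Some real place has Witt index at least $2$. Then $w_1=w_2$ is such a place.
\item Otherwise $w_1\neq w_2$ are real places of Witt index $1$.
\end{enumerate}
Let $\Sigma_i$ be the set of real places other than $w_i$. It is non-empty, because $f$ is definite at some real place by Hasse--Minkowski. For $k\geq5$, a \emph{$k$-block of type $i$} is a $k$-dimensional subspace of $V$ that is positive definite at the places of $\Sigma_i$ and, if $w_i$ is real, has signature $(k-1,1)$ at $w_i$. It is isotropic over $K_{w_i}$. In Cases I and II, every block has both types. We produce subspaces with prescribed real signatures by weak approximation, without further comment. For example, the orthogonal complement of a positive vector in a $(k+1)$-block is a $k$-block, and such vectors exist.

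We fix a non-principal ultrafilter on $\N$, and use the following notation.
\begin{itemize}
\item $X^*$ is the ultrapower of a set $X$. Elements of $X\subseteq X^*$ are called \emph{standard}. We write $X^\dagger$ for the ultrapower along a second ultrafilter, on an arbitrary index set. We use \L o\'s' theorem freely.
\item $O_i\subseteq O^*$ is the $O$-subalgebra of elements whose absolute values at the places of $\Sigma_i$ are bounded by a standard number.
\item $\varepsilon_i\in O^\times$ is a unit with $|\varepsilon_i|_\sigma<1$ for all $\sigma\in\Sigma_i$, given by Dirichlet's theorem. Then $O^*$ is the localization of $O_i$ at $\{\varepsilon_i^l\mid l\in\N^*\}$.
\item A non-zero $v\in V^*$ is \emph{tame} if $f(v)\in K$ and $v\in M^*$ for some lattice $M\subseteq V$. The group $\Gamma^*$ preserves tameness.
\end{itemize}

Finally, we recall three standard theorems. Let $W\subseteq V$ be a subspace and let $\Lambda\subseteq\Orth(W)$ be $S$-arithmetic.
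\begin{enumerate}
\item[(A)] If $\dim W\geq4$, $W$ is isotropic over $K_w$, and $m\in K^\times$, then the $K$-points of the quadric $\{y\in W\mid f(y)=m\}$ are dense in its points over the adeles away from $w$. This is a consequence of strong approximation for spin groups; see the appendix of \cite{ER06}.
\item[(C)] $\Lambda$ is cocompact in $\prod_{v\in S}\Orth(W\otimes K_v)$, since $W$ is anisotropic \cite[\S5.4]{PR94}.
\item[(D)] If $\dim W\geq5$ and $W$ is isotropic at some place of $S$, then the Zariski closure of $\Lambda$ contains $\SO(W)$ \cite[\S I.3.2]{Mar91}.
\end{enumerate}

\section{Diophantine sets and ultrapowers}

\subsection{A criterion}

The next lemma is a form of the classical preservation theorem for positive existential formulas.

\begin{lemma}\label{lem:criterion}
Let $A\subseteq\Gamma^k$. Suppose that $\phi(A^*)\subseteq A^\dagger$ for every ultrapower $\Gamma^\dagger$ and every homomorphism $\phi:\Gamma^*\to\Gamma^\dagger$ which is the identity on $\Gamma$. Then $A$ is Diophantine.
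\end{lemma}

\begin{proof}
Suppose not. List the Diophantine subsets of $A$ as $D_1,D_2,\dots$, choose $a_l\in A\smallsetminus(D_1\cup\dots\cup D_l)$, and let $a\in A^*$ be the class of $(a_l)$. Then $a\notin D_l^*$ for all $l$.

Let $F\subseteq\Gamma^*$ be a finite set containing the coordinates of $a$. Take unknowns $x_g$, $g\in F$, and the equations $x_gx_h=x_{gh}$ for $g,h,gh\in F$ and $x_g=g$ for $g\in F\cap\Gamma$. Projecting the solution set to the unknowns indexed by the coordinates of $a$ gives a Diophantine set $D$ with $a\in D^*$. Hence $D\not\subseteq A$, so there is a solution $\phi_F:F\to\Gamma$ with $\phi_F(a)\notin A$. Choose an ultrafilter on the collection of all such $F$ that contains $\{F\mid g\in F\}$ for every $g\in\Gamma^*$. Then $\phi(g)=[\phi_F(g)]$ is a homomorphism $\Gamma^*\to\Gamma^\dagger$ fixing $\Gamma$, and $\phi(a)\notin A^\dagger$. This is a contradiction.
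\end{proof}

\begin{lemma}\label{lem:dprm}
Every $O$-algebra homomorphism $\theta:O^*\to O^\dagger$ is injective. Its extension $K^*\to K^\dagger$ maps $A^*$ into $A^\dagger$, for every recursively enumerable $A\subseteq K^N$.
\end{lemma}

\begin{proof}
The set $\Z$ is Diophantine in the ring of integers of $K$, by \cite{Den80} if $K$ is totally real and by \cite{Phe88,Shl89} if $K$ has one complex place. The ring of integers is Diophantine in $O$ \cite[Chapter 4]{Shl07}. Each $x\in O$ satisfies $cx=\sum a_l\omega_l$, where $(\omega_l)$ is an integral basis, $a_l\in\Z$, and $c$ is a positive integer. So, by \cite{Mat70}, all recursively enumerable subsets of $O^N$ are Diophantine over the ring $O$, and hence are preserved by $\theta$. Apply this to $O\smallsetminus\{0\}$ and to $\{(x,c)\in O^N\times O\mid c\neq0,\ x/c\in A\}$.
\end{proof}

\subsection{Extending ring homomorphisms}

Fix $i\in\{1,2\}$. Choose $\delta\in O$ such that $-\delta$ is a square at $w_i$ and a non-square at all other places of $S$. This is possible because no other place is complex. Let
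\[
R=O[\sqrt{-\delta}],\qquad T=\{x+y\sqrt{-\delta}\in R\mid x^2+\delta y^2=1\}.
\]
Extend each $\sigma\in\Sigma_i$ to an embedding $R\to\mathbb C$. It maps $T$ into the unit circle. Exactly one place of $S$ splits in $K(\sqrt{-\delta})$, so by Dirichlet's theorem $T$ is a finitely generated abelian group of rank one.

\begin{lemma}\label{lem:torus}
There is $r\geq1$ such that the $r$th powers in $T$ form an infinite cyclic group $\alpha^\Z$ with the following properties.
\begin{enumerate}
\item There are odd powers of $\alpha$ arbitrarily close to $1$ at all places of $\Sigma_i$ simultaneously.
\item If $\beta,\gamma\in\alpha^\Z$, $\beta\neq1$, and $\beta+1$ divides $\gamma+1$ in $R$, then $\beta-1$ divides $\gamma-1$ in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha_0$ generate $T$ modulo torsion. We take $\alpha=\alpha_0^r$, with $r$ large and sufficiently divisible. Then the $r$th powers form the group $\alpha^\Z$, and its closure in $\prod_{\Sigma_i}S^1$ is connected. The even powers of $\alpha$ are dense in this closure, hence so are the odd ones. This proves the first claim.

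Schinzel \cite{Sch74} proved that if $a,b$ are coprime non-zero algebraic integers and $a/b$ is not a root of unity, then for every large $l$ there is a prime ideal modulo which $a/b$ has order exactly $l$. Some power of $\alpha_0$ is such a quotient, by finiteness of the class number, and for large $l$ the prime does not lie over $S$. Thus we can choose $r$ so that, for every $N\geq1$, there is a prime $\mathfrak p$ not over $S$ modulo which $\alpha$ has order exactly $2N$.

Write $\beta=\alpha^{\pm N}$ and $\gamma=\alpha^{N'}$, and take this prime $\mathfrak p$. Then $\beta\equiv-1$, so $\gamma\equiv-1$ and $\alpha^{2N'}\equiv1\pmod{\mathfrak p}$. Hence $N\mid N'$, and $\gamma$ is a power of $\beta$.
\end{proof}

\begin{proposition}\label{prop:extend}
Every $O$-algebra homomorphism $\theta:O_i\to O^\dagger$ extends uniquely to $O^*$.
\end{proposition}

\begin{proof}
It is enough to show that $\theta(z)$ is a unit whenever $z\in O_i$ is invertible in $O^*$. Let $R_i=O_i[\sqrt{-\delta}]$. This is the ring of elements of $R^*$ that are bounded at $\Sigma_i$, so $T^*\subseteq R_i$. Extend $\theta$ to an $R$-algebra homomorphism $R_i\to R^\dagger$. It maps $T^*$ into $T^\dagger$. Taking $r$th powers, it maps $\alpha^{\Z^*}$ into $\alpha^{\Z^\dagger}$.

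Choose an odd $k\in\N^*$ with $k/2\geq|z^{-1}|_\sigma$ for all $\sigma\in\Sigma_i$. By Lemma \ref{lem:torus}(1), there is $\beta=\alpha\beta_0^2$, with $\beta_0\in\alpha^{\Z^*}$, such that $|\beta-1|_\sigma\leq1/(2k)$ for all $\sigma\in\Sigma_i$. Put $\gamma=\beta^k$.

Since $k$ is odd, $(\gamma+1)/(\beta+1)\in R^*$. Since $|\beta+1|_\sigma\geq1$, this quotient lies in $R_i$. Hence $\theta(\beta)+1$ divides $\theta(\gamma)+1$. Also $\theta(\beta)=\alpha\,\theta(\beta_0)^2\neq1$. By Lemma \ref{lem:torus}(2),
\begin{equation}\label{eq:qprime}
\theta(\gamma)-1=q'\,(\theta(\beta)-1)\qquad\text{for some }q'\in R^\dagger .
\end{equation}

Now let $q=(\gamma-1)/(\beta-1)=\sum_{l<k}\beta^l\in R^*$. At each $\sigma\in\Sigma_i$, every summand is within $1/2$ of $1$, so $|q|_\sigma\geq k/2\geq|z^{-1}|_\sigma$. As $w_i\notin\Sigma_i$, the ring $O$ is dense in $\prod_{\Sigma_i}\mathbb R$, so $R$ is dense in $\prod_{\Sigma_i}\mathbb C$. Choose $x\in R^*$ with $|x-z^{-1}q^{-1}|_\sigma\leq|q|_\sigma^{-1}$ for all $\sigma\in\Sigma_i$. Then $x$ and $y=z^{-1}-qx$ lie in $R_i$, and
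\[
\beta-1=z\big((\gamma-1)x+(\beta-1)y\big)
\]
is an identity in $R_i$. Apply $\theta$, use \eqref{eq:qprime}, and cancel $\theta(\beta)-1$ in the domain $R^\dagger$. We get $1=\theta(z)\big(q'\theta(x)+\theta(y)\big)$. So $\theta(z)$ is a unit of $R^\dagger$, and therefore of $O^\dagger$.
\end{proof}

\section{Integral points on quadrics}

\subsection{Bounded denominators}

\begin{lemma}\label{lem:rep}
Let $k\geq0$ and let $W\subseteq V$ be a subspace of dimension at least $4k+5$. There is a lattice $M\subseteq W$ with the following property. Let $Y$ be the orthogonal complement in $W$ of $k$ vectors of $W$, and suppose that $Y$ is isotropic at a place $w\in S$. Let $0\neq m\in O$. For each real place $\sigma\neq w$, let $\Omega_\sigma$ be a non-empty open subset of $\{y\in Y\otimes K_\sigma\mid f(y)=m\}$. Then there is $y\in Y\cap M$ of norm $m$ that lies in every $\Omega_\sigma$.
\end{lemma}

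\begin{proof}
Let $v\notin S$. The Witt index of $W\otimes K_v$ is at least $2k+1$. So there are totally isotropic free $O_v$-modules $I_v,I_v'\subseteq W\otimes K_v$ of rank $2k+1$ on which $2\ip{\cdot}{\cdot}:I_v\times I_v'\to O_v$ is a perfect pairing. A fixed lattice in $W$ is unimodular at almost all $v$, and for those non-dyadic $v$ we can take $I_v,I'_v$ inside its completion. Hence there is a lattice $M$ whose completions contain all the $I_v$ and $I_v'$.

Given $Y$, the intersections $J,J'$ of $I_v,I_v'$ with $Y\otimes K_v$ are direct summands of rank at least $k+1$. Modulo $v$, the annihilator of $J$ has dimension at most $k$, so it does not contain $J'$. Thus there are $u\in J$ and $u'\in J'$ with $2\ip u{u'}=1$, and $f(u+mu')=m$. So the quadric $f=m$ in $Y$ has a point in the completion of $M$ at every $v\notin S$. It has points at the non-real places of $S$ because $\dim Y\geq5$. Now apply (A).
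\end{proof}

\begin{corollary}\label{cor:complete}
Let $U$ be a block of type $i$ and let $a_1,\dots,a_r\in U^\perp$. There is a lattice $M\subseteq V$ such that, for all $x_1,\dots,x_r\in O_i$, there is $s\in U^*$ for which $\sum x_la_l+s$ is tame, positive, and lies in $M^*$.
\end{corollary}

\begin{proof}
Scaling all the $a_l$ by one positive integer, we can assume that their inner products lie in $O$. Then $x=\sum x_la_l$ has norm in $O_i$. Choose a standard positive integer $m$ such that $m-f(x)$ is positive at $\Sigma_i$. Lemma \ref{lem:rep}, with $W=U$, $k=0$ and $w=w_i$, gives $s$ of norm $m-f(x)$ in the ultrapower of a fixed lattice.
\end{proof}

\subsection{Chains of orthogonal vectors}

This is where the rank condition \eqref{eq:rank} enters.

\begin{lemma}\label{lem:chain}
Let $X$ be a positive subspace with $\dim X\leq6$, and let $m_1,m_2\in O$ be such that $m_i$ is positive at $\Sigma_i$. There is a lattice $M\subseteq X^\perp$ with the following property. If $u_0,u_3\in X^\perp$ are linearly independent and have norms $m_2,m_1$, respectively, then there are $u_1,u_2\in M$ of norms $m_1,m_2$, respectively, such that
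\[
\ip{u_0}{u_1}=\ip{u_1}{u_2}=\ip{u_2}{u_3}=0.
\]
\end{lemma}

\begin{proof}
Let $W=X^\perp$. At each real place, $W$ has the same negative index as $V$, and positive index at least $12$. Let $M$ be given by Lemma \ref{lem:rep} with $k=2$.

The space $Y=W\cap u_0^\perp$ is isotropic at $w_1$. In Case I this holds by dimension, in Case II because the negative index drops by at most one, and in Case III because $m_2$ is positive at $w_1$. So Lemma \ref{lem:rep} gives vectors $u_1\in Y\cap M$ of norm $m_1$, subject to any non-empty open conditions at $\Sigma_1$. We claim that $u_1$ can be chosen so that $Y'=W\cap u_1^\perp\cap u_3^\perp$ is isotropic at $w_2$. A second application of Lemma \ref{lem:rep} then gives $u_2\in Y'\cap M$.

In Case I, any $u_1$ works.

In Case III, $w_2\in\Sigma_1$, so $m_1$ is positive at $w_2$. There is a vector of norm $m_1$ in $Y\otimes K_{w_2}$ orthogonal to $u_3$. Take $u_1$ close to it. Then $\Span\{u_1,u_3\}$ is positive definite at $w_2$, so $Y'$ is indefinite there.

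In Case II, put $w=w_1=w_2$. All places of $S$ are real. The functional $\ell=\ip{\cdot}{u_3}$ is non-zero on $Y$, and maps $Y\cap M$ into a fractional ideal of $O$. For $\sigma\in\Sigma_1$, the quadric $f=m_1$ in $Y\otimes K_\sigma$ has a point $y_0\in\ker\ell$. Its tangent space $y_0^\perp$ differs from $\ker\ell$, so the quadric has points near $y_0$ at which $\ell$ is non-zero and arbitrarily small. We can therefore make $\ell(u_1)$ non-zero and arbitrarily small at all places of $\Sigma_1$. By the product formula, we can make $|\ell(u_1)|_w>|m_1|_w$. Then $\Span\{u_1,u_3\}$ has signature $(1,1)$ at $w$, so $Y'$ is indefinite there.
\end{proof}

\section{Generation in the ultrapower}

\subsection{Standard configurations}

\begin{lemma}\label{lem:standard}
Let $X\subseteq V$ be a subspace, and let $v_1,\dots,v_k\in(X^\perp)^*$ be tame vectors whose inner products all lie in $K$. There is $g\in\Gamma_X^*$ such that all the $g^{-1}v_l$ are standard.
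\end{lemma}

\begin{proof}
Choose a $\Gamma_X$-stable lattice $M\subseteq X^\perp$ with $v_l\in M^*$ for all $l$. It is enough to show that the tuples in $M^k$ with the Gram matrix of $(v_l)$ form finitely many $\Gamma_X$-orbits. Fix one such tuple $t$. Since $f$ is anisotropic, Witt's theorem shows that all of them lie in the orbit of $t$ under $G=\prod_{v\in S}\Orth(X^\perp\otimes K_v)$. By (C), $G=\Gamma_X\Omega$ with $\Omega$ compact. So each $\Gamma_X$-orbit meets $\Omega t\cap M^k$. This set is finite, since $M$ is discrete in $\prod_{v\in S}X^\perp\otimes K_v$.
\end{proof}

\subsection{Stabilizers of blocks}

\begin{theorem}\label{thm:generation}
Let $X$ be a positive subspace with $0\leq\dim X\leq6$. Then $\Gamma_X^*$ is generated by $\Gamma_X$ and the groups $\Gamma_C^*$, where $C$ ranges over the $7$-blocks containing $X$.
\end{theorem}

\begin{proof}
If $\dim X<6$, put $m_1=m_2=1$. If $\dim X=6$, choose $m_i\in O$ positive at $\Sigma_i$, and negative at $w_i$ if $w_i$ is real. Let $\mathcal Y$ be the set of standard vectors in $X^\perp$ of norm $m_1$ or $m_2$. Both norms occur, by Hasse--Minkowski. For $y\in\mathcal Y$, the space $X+Ky$ is positive if $\dim X<6$, and is a $7$-block if $\dim X=6$. Let $N$ be the group generated by $\Gamma_X$ and the groups $\Gamma_{X+Ky}^*$, $y\in\mathcal Y$. By downward induction on $\dim X$, it is enough to prove that $N=\Gamma_X^*$.

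Suppose that $u\in N\mathcal Y$ and that $u'\in(X^\perp)^*$ is tame, has norm $m_1$ or $m_2$, and is orthogonal to $u$. We claim that $u'\in N\mathcal Y$. Indeed, write $u=\nu y$. Then $\nu^{-1}u'$ is tame and orthogonal to $X+Ky$. By Lemma \ref{lem:standard}, it lies in $\Gamma_{X+Ky}^*\mathcal Y$.

Fix $a,u_0\in\mathcal Y$ of norms $m_1,m_2$, respectively, and let $g\in\Gamma_X^*$. If $ga=cu_0$, then $c^2=m_1/m_2$, so $c$ is standard and $ga\in\mathcal Y$. Otherwise, Lemma \ref{lem:chain} gives a chain $u_0,u_1,u_2,ga$ of tame vectors in which consecutive terms are orthogonal, and the claim gives $ga\in N\mathcal Y$. In both cases $ga=\nu y$, with $\nu\in N$ and $y\in\mathcal Y$. The standard vectors $a$ and $y$ lie in one $\Gamma_X^*$-orbit, so $y=\gamma a$ for some $\gamma\in\Gamma_X$. Then $\gamma^{-1}\nu^{-1}g\in\Gamma_{X+Ka}^*\subseteq N$, and $g\in N$.
\end{proof}

\begin{remark}
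By saturation, Theorem \ref{thm:generation} says that $\Gamma_X$ has finite width with respect to a finite set together with finitely many of the subgroups $\Gamma_C$. This is the dictionary between width and generation used in \cite{AM23}.
\end{remark}

\section{Proof of Theorem \ref{thm:rigidity}}\label{sec:rigidity}

Fix a homomorphism $\phi:\Gamma^*\to\Gamma^\dagger$ which is the identity on $\Gamma$.

\subsection{The action of $\phi$ on vectors}

\begin{lemma}\label{lem:centralizer}
\begin{enumerate}
\item If $C$ is a block and $g\in\Gamma_C^*$, then $\phi(g)$ acts on $C$ as a scalar $\pm1$.
\item If $e\in V$ is positive and $g\in\Gamma_e^*$, then $\phi(g)e=\pm e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $g$ commutes with $\Gamma_{C^\perp}$, so $\phi(g)$ does too. By (D), $\Gamma_{C^\perp}$ acts absolutely irreducibly on $C$. It acts trivially on $C^\perp$, so its linear span contains $\End(C)\oplus0$. Hence $\phi(g)$ acts on $C$ as a scalar, which is $\pm1$. The second claim follows from the first and Theorem \ref{thm:generation} with $X=Ke$.
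\end{proof}

\begin{definition}
Let $v$ be a tame positive vector. By Lemma \ref{lem:standard}, $v=gv_0$ with $g\in\Gamma^*$ and $v_0\in V$. Define $\phi(v)=\pm\phi(g)v_0\in V^\dagger$.
\end{definition}

This is well defined up to sign. Indeed, if also $v=g'v_0'$, then $v_0'=\gamma v_0$ for some $\gamma\in\Gamma$. Thus $g^{-1}g'\gamma\in\Gamma_{v_0}^*$, and Lemma \ref{lem:centralizer}(2) applies.

\begin{lemma}\label{lem:vectors}
Let $u,v$ be tame positive vectors.
\begin{enumerate}
\item If $v$ is standard, then $\phi(v)=\pm v$. For $g\in\Gamma^*$, $\phi(gv)=\pm\phi(g)\phi(v)$.
\item If $\ip uv\in K$, then $\ip{\phi(u)}{\phi(v)}=\pm\ip uv$. Also $f(\phi(v))=f(v)$.
\item If $M$ is a $\Gamma$-stable lattice and $v\in M^*$, then $\phi(v)\in M^\dagger$.
\item If $Y\subseteq V$ is a subspace containing a positive vector and $v\perp Y$, then $\phi(v)\perp Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
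Claims 1 and 3 follow from the definition. Claim 2 follows by applying Lemma \ref{lem:standard} to the pair $(u,v)$. Claim 4 follows from Claims 1 and 2, because $Y$ is spanned by its positive vectors.
\end{proof}

Every subspace of codimension at most $17$ contains a positive vector. So, by Claim 4, if $\dim Y\leq17$ and $v\in Y^*$, then $\phi(v)\in Y^\dagger$.

\subsection{The ring homomorphism of a block}\label{subsec:block}

Let $\{i,j\}=\{1,2\}$ and let $B$ be a $6$-block of type $i$. There is a $6$-block $B'\perp B$ of type $j$: if $w_j$ is real, then $B^\perp$ is indefinite at $w_j$ in both Case II and Case III. Choose any such $B'$. Choose a positive plane $P$ orthogonal to $B+B'$, an orthogonal basis $e_1,e_2$ of $P$ with norms in $O$, and a positive vector $e_0\in B$. Put
\[
D=Ke_0+P,\qquad U=B\cap e_0^\perp .
\]
Then $D$ is positive, $U$ is a $5$-block of type $i$, and $D,U,B'$ are pairwise orthogonal.

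\begin{lemma}\label{lem:slope}
Let $a,a'\in D$ be non-zero and orthogonal, and let $t\in O_i$. There is $t'\in K^\dagger$ such that, for every tame positive $v\in(D+U)^*$,
\[
\ip va=t\ip v{a'}\quad\Longrightarrow\quad\ip{\phi(v)}a=t'\ip{\phi(v)}{a'}.
\]
\end{lemma}

\begin{proof}
There is a unit $\lambda$ of $O^*$ such that $\lambda,\lambda t\in O_j$ and $\lambda^{-1}\in O_i$. In Cases I and II, take $\lambda=1$. In Case III, Dirichlet's theorem gives a unit with $|\lambda|_{w_i}\leq(1+|t|_{w_i})^{-1}$ whose absolute values at the places other than $w_1,w_2$ lie between two standard positive constants. By the product formula, $|\lambda^{-1}|_{w_j}$ is bounded, as required.

By Corollary \ref{cor:complete}, there are tame positive vectors
\[
u=\lambda(a-ta')+s,\quad s\in(B')^*,\qquad\qquad u'=\lambda^{-1}a+s',\quad s'\in U^*.
\]
By Lemma \ref{lem:vectors}(4), $\phi(u)\in\mu a+\nu a'+(B')^\dagger$ for some $\mu,\nu\in K^\dagger$, and $\phi(u')\in(Ka+U)^\dagger$. Since $\ip u{u'}=f(a)$ is standard and non-zero, $\ip{\phi(u)}{\phi(u')}\neq0$. Hence $\mu\neq0$.

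If $v\in(D+U)^*$ and $\ip va=t\ip v{a'}$, then $v\perp u$. So $\phi(v)\perp\phi(u)$, and $\phi(v)\in(D+U)^\dagger$. Thus $t'=-\nu/\mu$ works.
\end{proof}

\begin{definition}
Let $x_1,x_2\in O_i$. A \emph{lift} of $(x_1,x_2)$ is a tame positive $v\in(D+U)^*$ with
\[
\ip v{e_0}=1,\qquad\ip v{e_1}=x_1,\qquad\ip v{e_2}=x_2 .
\]
For a lift $v$, we choose the sign of $\phi(v)$ so that $\ip{\phi(v)}{e_0}=1$.
\end{definition}

By Corollary \ref{cor:complete}, there is a single lattice $M$ such that every pair has a lift in $M^*$.

\begin{lemma}\label{lem:theta}
There is an $O$-algebra homomorphism $\theta:O^*\to O^\dagger$ such that $\ip{\phi(v)}{e_l}=\theta(x_l)$, for $l=1,2$ and every lift $v$ of a pair $(x_1,x_2)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:slope} with $a'=e_0$ and $a=e_1$, $e_2$, $e_1+e_2$. We get functions $\theta,\theta',\theta'':O_i\to K^\dagger$ such that every lift $v$ of $(x_1,x_2)$ satisfies
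\[
\ip{\phi(v)}{e_1}=\theta(x_1),\quad\ip{\phi(v)}{e_2}=\theta'(x_2),\quad\ip{\phi(v)}{e_1+e_2}=\theta''(x_1+x_2).
\]
A lift of $(t,t)$ is orthogonal to the standard positive vector $e_1-e_2$, so $\theta'=\theta$. For $c\in O$, a lift of $(c,0)$ is orthogonal to $e_1-ce_0$, so $\theta(c)=c$. Next, $\theta''(x_1+x_2)=\theta(x_1)+\theta(x_2)$. Putting $x_2=0$ gives $\theta''=\theta$, so $\theta$ is additive.

Now apply Lemma \ref{lem:slope} to $a=e_1$, $a'=e_2$ and $t\in O_i$. A lift of $(ty,y)$ gives $\theta(ty)=t'\theta(y)$ for all $y\in O_i$. Putting $y=1$ gives $t'=\theta(t)$, so $\theta$ is multiplicative.

By Lemma \ref{lem:vectors}(3), there is a standard non-zero $d\in O$ with $\theta(O_i)\subseteq d^{-1}O^\dagger$. If $l$ is a standard integer larger than all the valuations of $d$, then $y^l\in d^{-1}O^\dagger$ implies $y\in O^\dagger$. As $\theta(O_i)$ is a ring, it lies in $O^\dagger$. Finally, extend $\theta$ to $O^*$ by Proposition \ref{prop:extend}.
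\end{proof}

By Lemma \ref{lem:dprm}, an $O$-algebra homomorphism $O^*\to O^\dagger$ extends to a $K$-embedding $K^*\to K^\dagger$. It therefore acts, coordinate by coordinate, on vectors and on linear maps.

\begin{definition}
An $O$-algebra homomorphism $\theta:O^*\to O^\dagger$ \emph{represents $\phi$ off $B$} if $\phi(v)=\pm\theta(v)$ for every tame positive $v\perp B$.
\end{definition}

\begin{proposition}\label{prop:represent}
The homomorphism $\theta$ of Lemma \ref{lem:theta} represents $\phi$ off $B$. Every homomorphism that represents $\phi$ off $B'$ is equal to $\theta$.
\end{proposition}

\begin{proof}
Let $v\perp B$ be tame and positive, and put $p=\ip v{e_1}$, $q=\ip v{e_2}$. Choose $0\neq\rho\in O^*$ with $\rho p,\rho q\in O_i$; a standard integer times a non-standard power of $\varepsilon_i$ will do. Let $u$ be a lift of $(\rho f(e_1)q,\,-\rho f(e_2)p)$. Then
\[
u\in\rho(qe_1-pe_2)+B^*,\qquad\phi(u)\in\theta(\rho)\big(\theta(q)e_1-\theta(p)e_2\big)+B^\dagger .
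\]
We have $u\perp v$, so $\phi(u)\perp\phi(v)$. Also $\phi(v)\perp B$ and $\theta(\rho)\neq0$. Therefore
\[
\ip{\theta(v)}{e_2}\ip{\phi(v)}{e_1}=\ip{\theta(v)}{e_1}\ip{\phi(v)}{e_2}.
\]
This says that $\phi(v)\wedge\theta(v)\in\bigwedge^2(B^\perp)^\dagger$ is orthogonal to $e_1\wedge e_2$. Applying this to $\gamma^{-1}v$ for $\gamma\in\Gamma_B$, we see that it is orthogonal to all the $\gamma(e_1\wedge e_2)$. Since $B^\perp$ contains $B'$, (D) shows that these span the irreducible module $\bigwedge^2B^\perp$. So $\phi(v)$ and $\theta(v)$ are proportional. They have the same non-zero norm, so $\phi(v)=\pm\theta(v)$.

Suppose that $\tilde\theta$ represents $\phi$ off $B'$. A lift $v$ of $(t,0)$ is orthogonal to $B'$. With our choice of sign, $\phi(v)=\tilde\theta(v)$, so $\tilde\theta(t)=\ip{\phi(v)}{e_1}=\theta(t)$. Thus $\tilde\theta=\theta$ on $O_i$, and hence on $O^*$.
\end{proof}

Apply Proposition \ref{prop:represent} also with the roles of $B$ and $B'$ exchanged. We conclude that, for every $6$-block $B$, exactly one homomorphism $\theta_B$ represents $\phi$ off $B$, and that
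\begin{equation}\label{eq:link}
\theta_B=\theta_{B'}\quad\text{whenever $B\perp B'$ are $6$-blocks of types $1$ and $2$.}
\end{equation}

\subsection{Independence of the block}

\begin{lemma}\label{lem:independent}
The homomorphism $\theta_B$ does not depend on $B$.
\end{lemma}

\begin{proof}
By \eqref{eq:link}, it is enough to consider blocks of type $1$. Let $\mathcal B$ be the space of tuples $(B_\sigma)$, indexed by the real places, where $B_\sigma\subseteq V\otimes K_\sigma$ has signature $(5,1)$ if $\sigma=w_1$ and $(6,0)$ otherwise. Each factor of $\mathcal B$ is a homogeneous space of a real orthogonal group whose stabilizers meet all connected components. So $\mathcal B$ is connected. The $6$-blocks of type $1$ are dense in it.

Call two points $(B_\sigma),(\tilde B_\sigma)$ \emph{adjacent} if $B_\sigma+\tilde B_\sigma$ has signature $(11,1)$ for $\sigma=w_1$ and $(12,0)$ for the other $\sigma$. This is an open condition, and every point is adjacent to some point. If two blocks $B,\tilde B$ are adjacent, then $(B+\tilde B)^\perp$ has positive index at least $6$ at every real place, and it is indefinite at $w_2$ if $w_2$ is real. So it contains a $6$-block of type $2$, and $\theta_B=\theta_{\tilde B}$ by \eqref{eq:link}.

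Given $x\in\mathcal B$, choose a block $\tilde B$ adjacent to $x$. All blocks near $x$ are adjacent to $\tilde B$, so they have the same homomorphism. Thus $B\mapsto\theta_B$ extends to a locally constant function on $\mathcal B$, and is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $\theta$ be the common value of the $\theta_B$. The elements $g\in\Gamma^*$ with $\phi(g)=\pm\theta(g)$ form a subgroup containing $\Gamma$. By Theorem \ref{thm:generation} with $X=0$, it is enough to show that this subgroup contains $\Gamma_C^*$ for every $7$-block $C$.

Let $g\in\Gamma_C^*$, put $\chi=\theta(g)^{-1}\phi(g)$, and choose a $6$-block $B\subseteq C$. For a standard positive $e\in B^\perp$, the vector $ge$ is tame, positive, and orthogonal to $B$. Hence $\phi(g)e=\pm\theta(g)e$, that is, $\chi e=\pm e$. The positive vectors of $B^\perp$ are not contained in a union of two proper subspaces, so $\chi$ acts on $B^\perp$ as a scalar $\pm1$. By Lemma \ref{lem:centralizer}(1), it also acts on $C$ as a scalar. Since $C\cap B^\perp\neq0$ and $C+B^\perp=V$, we get $\chi=\pm1$.
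\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A\subseteq\Gamma^k$ be recursively enumerable, with $Z^kA=A$. Let $\phi:\Gamma^*\to\Gamma^\dagger$ be a homomorphism fixing $\Gamma$, and let $\theta$ be given by Theorem \ref{thm:rigidity}. Writing elements of $\Gamma$ as matrices, $A$ is a recursively enumerable subset of $K^{kn^2}$. For $a\in A^*$, Lemma \ref{lem:dprm} gives $\theta(a)\in A^\dagger$. The coordinates of $\phi(a)$ and of $\theta(a)$ lie in $\Gamma^\dagger$ and agree up to sign, so the signs lie in $Z$. Hence $\phi(a)\in A^\dagger$. By Lemma \ref{lem:criterion}, $A$ is Diophantine.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
Assume \eqref{eq:rank}. Choose $\gamma\in\Gamma$ of infinite order and a recursively enumerable, non-recursive set $E\subseteq\N$. By Theorem \ref{thm:main}, $Z\cdot\{\gamma^m\mid m\in E\}$ is Diophantine. So there are finitely many systems of equations with a parameter $x$ such that $m\in E$ if and only if one of them is solvable with $x=\gamma^m$. An algorithm for the Diophantine problem would decide $E$.

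If \eqref{eq:rank} fails, then $\Gamma$ is finite or acts properly and cocompactly on real hyperbolic space. In both cases it is hyperbolic, and \cite{DG10} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:npc}]
For the first claim, take $K=\mathbb Q(\sqrt2)$, $S$ the set of real places,
\[
f=x_1^2+\dots+x_{34}^2-\sqrt2\,(x_{35}^2+x_{36}^2),
\]
and $\Gamma$ torsion-free. Then $\Gamma=\pi_1(M)$, where $M$ is a closed quotient of the symmetric space of $\SO(34,2)$. Given a system of equations, attach to $M$ a loop for each unknown and a disc for each equation. The resulting complex retracts onto $M$ exactly when the system is solvable.

For the second claim, take $f=x_1^2+\dots+x_{36}^2$ and a torsion-free finite index subgroup of $\SO_f(\Z[1/p])$. It acts properly and cocompactly on a Euclidean building, so it is biautomatic \cite{Swi06}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:model}]
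Finitely generated subgroups are recursively enumerable, which gives the first claim. For the second, choose a computable bijection $\Z\to\Gamma$. It carries the graphs of addition and multiplication to recursive subsets of $\Gamma^3$, which are Diophantine by Theorem \ref{thm:main}. Its inverse carries the graph of the group law to a recursive subset of $\Z^3$, which is Diophantine by \cite{Mat70}.
\end{proof}

\begin{thebibliography}{BMP24}

\bibitem[AM22]{AM22} N. Avni and C. Meiri, \emph{On the model theory of higher rank arithmetic groups}, Duke Math. J. 172 (2023).

\bibitem[AM23]{AM23} N. Avni and C. Meiri, \emph{Conjugacy width in uniform higher rank arithmetic groups}, arXiv preprint, 2023.

\bibitem[BMP24]{BMP24} E. Bunina, A. Myasnikov and E. Plotkin, \emph{The Diophantine problem in Chevalley groups}, J. Algebra 650 (2024).

\bibitem[CHR20]{CHR20} L. Ciobanu, D. Holt and S. Rees, \emph{Equations in groups that are virtually direct products}, J. Algebra 545 (2020).

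\bibitem[DG10]{DG10} F. Dahmani and V. Guirardel, \emph{Foliations for solving equations in groups: free, virtually free, and hyperbolic groups}, J. Topol. 3 (2010).

\bibitem[Den80]{Den80} J. Denef, \emph{Diophantine sets over algebraic integer rings II}, Trans. Amer. Math. Soc. 257 (1980).

\bibitem[DM06]{DM06} V. Diekert and A. Muscholl, \emph{Solvability of equations in graph groups is decidable}, Internat. J. Algebra Comput. 16 (2006).

\bibitem[ER06]{ER06} I. Erovenko and A. Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory 119 (2006).

\bibitem[Kne79]{Kne79} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979).

\bibitem[Mak82]{Mak82} G. S. Makanin, \emph{Equations in a free group}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

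\bibitem[Mat70]{Mat70} Yu. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR 191 (1970).

\bibitem[MS21]{MS21} A. Myasnikov and M. Sohrabi, \emph{The Diophantine problem in the classical matrix groups}, Izv. Math. 85 (2021).

\bibitem[Phe88]{Phe88} T. Pheidas, \emph{Hilbert's tenth problem for a class of rings of algebraic integers}, Proc. Amer. Math. Soc. 104 (1988).

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RS95]{RS95} E. Rips and Z. Sela, \emph{Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995).

\bibitem[Rom77]{Rom77} V. A. Roman'kov, \emph{Unsolvability of the endomorphic reducibility problem in free nilpotent groups and in free rings}, Algebra i Logika 16 (1977).

\bibitem[Sch74]{Sch74} A. Schinzel, \emph{Primitive divisors of the expression $A^n-B^n$ in algebraic number fields}, J. Reine Angew. Math. 268/269 (1974).

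\bibitem[Shl89]{Shl89} A. Shlapentokh, \emph{Extension of Hilbert's tenth problem to some algebraic number fields}, Comm. Pure Appl. Math. 42 (1989).

\bibitem[Shl07]{Shl07} A. Shlapentokh, \emph{Hilbert's tenth problem: Diophantine classes and extensions to global fields}, Cambridge University Press, 2007.

\bibitem[\'Swi06]{Swi06} J. \'Swi\k{a}tkowski, \emph{Regular path systems and (bi)automatic groups}, Geom. Dedicata 118 (2006).

\end{thebibliography}

\end{document}
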